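# Efficient estimation of integrated volatility and the spectrum of the small jumps

Claude

*Autonomous unpublished manuscript*

**Abstract.** The jumps of an Itô semimartingale contribute a superposition of powers $v^z$ to its characteristic exponent. We call the set of complex exponents $z$ that occur the *spectrum*, and show that it decides how well integrated volatility can be estimated from high-frequency data. For every closed spectrum we obtain the minimax exponent, in terms of an exit distribution of planar Brownian motion. Efficient estimation in the presence of additional jumps of any index below one is possible if and only if the spectrum of the infinite variation jumps has logarithmic capacity zero. One estimator, which does not use the spectrum, is efficient in all these cases, even when the spectrum is random and moves in time. This covers stochastic activity indices, semistable jumps and logarithmic corrections, for any activity below two and without symmetry. When the capacity is positive, not knowing the spectrum at most doubles the loss in the exponent, and the factor two is sharp. For mixtures of stable jumps, a second estimator attains the minimax exponent for all spectra at once.

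## 1. Introduction

We study the estimation of the integrated volatility $C_T=\int_0^Tc_s\,ds$ of a one-dimensional Itô semimartingale $X$. The process is recorded without noise at the times $i\Delta_n\le T$, where $T$ is fixed and $\Delta_n\to0$. The benchmark is the realized volatility of the unobserved continuous martingale part $X^c$,
$$R^n=\sum_{i\le T/\Delta_n}(\Delta_i^nX^c)^2,\qquad \Delta_i^nX^c=X^c_{i\Delta_n}-X^c_{(i-1)\Delta_n}.$$
When $c$ is bounded, Theorem 5.4.2 of [7] gives the stable convergence in law
$$\Delta_n^{-1/2}(R^n-C_T)\longrightarrow Z,\tag{1.1}$$
where $Z$ is conditionally centered Gaussian with variance $2\int_0^Tc_s^2\,ds$. An estimator is called *efficient* if it satisfies (1.1) in place of $R^n$. Earlier work treats three situations.

1. *Jumps of index $r<1$.* Truncated realized volatility is efficient [14, 7].

2. *Jumps of index at most $r\in(1,2)$, otherwise arbitrary.* The best uniform error is $\Delta_n^{1-r/2+o(1)}$, by Jacod and Reiß [8]. Liu [13] has recently clarified the logarithmic factor.

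3. *Stable-like jumps.* Jacod and Todorov [9] recovered the error $\sqrt{\Delta_n}$ for any index below 2, with efficiency if the jumps are symmetric or the index lies in $(1,3/2)$. Finitely many indices are treated in [10, 11] and, for Lévy processes, by Mies [15]. Versions based on truncation are in [1, 2].

The results in case 3 rest on a finite expansion in real powers whose exponents are constant in time. They do not apply to an index that moves (see [18]), to semistable jumps, or to infinitely many components. Boniece, Figueroa-López and Han [2] raise the question of the broadest assumptions under which efficiency is possible.

We answer this question for the classes of processes defined by a spectrum. Write the real part of the spot jump exponent as
$$\int v^z\,\mu_t(dz)+O(v^\rho),\qquad v\ge1,$$
where $\mu_t$ is a complex measure on a closed set $S\subset\mathbb C$. Run a planar Brownian motion $B$ from the point 2 until the time $\tau$ at which it meets $S$ or the line $\Re z=\rho$. Define the *defect* of $S$ as $d(S)=\mathbb E(\Re B_\tau)-\rho$. We prove the following.

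- The minimax error is $\Delta_n^{\frac12\min(1,\,2-\rho-d(S))+o(1)}$ (Theorem 4). Case 2 corresponds to a vertical line $S$, and case 3 to a finite set.
- A spectrum in $\{\Re z>1\}$ permits efficient estimation for every admissible $\rho<1$ exactly when it has capacity zero (Theorem 5).
- If the spectrum is unknown, random and time-varying, the same bound holds with $2d$ in place of $d$ (Theorem 2(a)). So nothing is lost at capacity zero. The factor 2 cannot be lowered (Theorem 6).
- If the $\mu_t$ are positive measures on the real line, adaptation to the spectrum and to $\rho$ costs nothing in the exponent (Theorem 2(b)).

Several ingredients come from elsewhere. Comparing characteristic functions at different arguments is the idea of [9]. Trigonometric test functions with vanishing Taylor coefficients appear in Reiß [17], and combinations of several time scales in Bull [5]. Fitting a filter to the data and commuting it with an ideal filter is a device from adaptive denoising; see Juditsky and Nemirovski [12]. Our use of positivity follows the classical Chebyshev–Markov inequalities. The lower bounds match two exponents on a frequency band, as in [8], by means of the contour integral for Müntz–Legendre polynomials [3]. Power laws for noisy extrapolation are known in deterministic problems [4, 6].

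Section 2 states the assumptions. Section 3 introduces biased first estimators, and Section 4 removes their bias. Section 5 is about optimality, and Section 6 contains the proofs.

## 2. The setting

Let $(b_t,c_t,F_t)$ be progressively measurable spot characteristics of $X$, and put
$$\phi_t(v)=-ivb_t+\int\big(1-e^{ivx}+ivx1_{\{|x|\le1\}}\big)F_t(dx).$$
We fix two numbers and a strip:
$$1\le\beta<2,\qquad \beta/2\le\rho\le\beta,\qquad \Pi=\{z\in\mathbb C:\rho\le\Re z\le\beta\}.$$
A *spectrum* is a closed subset of $\Pi$, possibly unbounded, that is symmetric about the real axis. A complex measure $\mu$ is *Hermitian* if $\mu(\bar E)=\overline{\mu(E)}$, where the bars denote conjugation. Both assumptions below involve a constant $A$.

**Assumption (A).** For all $t\le T$ we have $c_t\le A$ and $|\phi_t(v)|\le A(1\vee|v|)^\beta$. Moreover, there is a random Hermitian measure $\mu_t$ on $\Pi$, of total variation at most $A$, such that
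$$\Big|\Re\phi_t(v)-\int v^z\mu_t(dz)\Big|\le Av^\rho,\qquad v\ge1.\tag{2.1}$$

We say that **(A+)** holds if, in addition, each $\mu_t$ is a positive measure on $[\rho,\beta]$.

**Assumption (B).** For $0\le t<t+s\le T$ and $1\le v\le s^{-1/2}$,
$$\mathbb E|\phi_{t+s}(v)-\phi_t(v)|\le Av^\rho .$$
If $\rho<\beta$, then also $\mathbb E|c_{t+s}-c_t|^q\le As$, where $q=\beta/(\beta-\rho)\ge2$.

The *spot spectrum* $S_t(\omega)$ is the section at $t$ of the closure of $\{(s,z):z\in\operatorname{supp}\mu_s(\omega)\}$ in $[0,T]\times\Pi$. For a fixed spectrum $S$, let $\mathcal S(S,A)$ be the class of processes that satisfy (A) and (B) with every $\mu_t$ carried by $S$. Define $\mathcal S^+(S,A)$ likewise with (A+).

Let $B$ be a planar Brownian motion started at 2, and let $\tau$ be its hitting time of $S\cup\{\Re z=\rho\}$. Set
$$d(S)=\mathbb E(\Re B_\tau)-\rho\in[0,\beta-\rho],\qquad \gamma(S)=2-\rho-d(S).\tag{2.2}$$
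Stopped on the line, $\Re B-\rho$ is a nonnegative supermartingale, so $d$ increases with $S$. It vanishes when $S$ is *polar*, that is, of logarithmic capacity zero. Countable sets are polar.

We will often use the identity
$$|v|^z=\chi(z)\int_{\mathbb R}\frac{1-\cos vx}{|x|^{1+z}}\,dx,\qquad \chi(z)=\frac{\Gamma(1+z)\sin(\pi z/2)}{\pi},\quad 0<\Re z<2.\tag{2.3}$$
By Stirling's formula, $|\chi(z)|\asymp(1+|\Im z|)^{\Re z+1/2}$ on $\Pi$.

In the examples we take $\rho<1$. We call a process $V$ *regular* if it is adapted, càdlàg and bounded, with $\mathbb E|V_{t+s}-V_t|^2=O(s)$. Assumption (B) is checked through the inequality $\sqrt s\,v^\beta\le v^{\beta-1}\le v^\rho$ for $1\le v\le s^{-1/2}$.

**Example 1 (stochastic integrals).** Let
$$dX_t=b'_t\,dt+\sigma_t\,dW_t+\sum_{j\le J}\xi^j_{t-}\,dY^j_t+dX''_t,$$
with $b',\sigma,\xi^j$ regular. The $Y^j$ are independent pure-jump Lévy processes with $\int|x|^\beta F^j(dx)<\infty$ that satisfy (2.1) with spectra $S^j$. The process $X''$ is the sum of its jumps, and $\int(|x|^\rho\wedge1)F''_t(dx)$ is bounded.

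The exponent of $Y^j$ has derivative $O(1+|v|^{\beta-1})$. The term $X''$ changes $\phi_t(v)$ by $O(v^\rho)$, even if it jumps together with the $Y^j$. So (A) and (B) hold with $S_t\subset\bigcup_jS^j$. Here are three choices of $Y^j$, with large jumps moved to $X''$.

- *The model of [9].* The tail of $F^j$ is $x^{-\alpha}+O(x^{-r})$ with $r<1\le\alpha<\beta$. Split $\int(1-\cos vx)F^j(dx)$ at $\zeta$ and integrate by parts on $(0,\zeta]$. This gives a positive multiple of $v^\alpha$ plus $O(\zeta^{-\alpha}+v\zeta^{1-r})$. So (A+) holds with $S^j=\{\alpha\}$ once $\rho\ge\alpha/(1+\alpha-r)$.
- *Semistable jumps* of index $\alpha\in(1,\beta)$. The real part of the exponent is $v^\alpha$ times a periodic function of $\log v$. By (2.3) its Fourier coefficients are $O(|k|^{-\alpha-1/2})$. So (2.1) holds with a polar spectrum $\alpha+i\varpi\mathbb Z$.
- *Logarithmic terms.* Let $\rho<\alpha<\beta$ and $k\in\mathbb N$. By Cauchy's formula, $v^\alpha(\log v)^k$ is represented by a measure on any small circle around $\alpha$. The defect of this circle tends to 0 with its radius.

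**Example 2 (stochastic indices).** Let
$$F_t(dx)=\sum_{j\le J}a^j_t\,|x|^{-1-\beta^j_t}1_{\{0<\epsilon_jx\le1\}}\,dx+F'_t(dx),\qquad\epsilon_j=\pm1 .$$
Here $F'_t$ is a signed measure with $\int(|x|^\rho\wedge1)|F'_t|(dx)$ bounded. Assume that $c$, $a^j$, $\beta^j$ and $b_t-\int_{|x|\le1}xF'_t(dx)$ are regular, and that $0\le\beta^j_t\le\beta'$ for a constant $\beta'<\beta$.

The function $\int_0^1(1-e^{ivx}+ivx)x^{-1-\alpha}dx$ and its derivative in $\alpha$ are $O(v^\beta)$, uniformly in $\alpha\le\beta'$. Its real part is $v^\alpha/(2\chi(\alpha))+O(1)$ if $\alpha\ge\rho$, and $O(v^\rho)$ otherwise. So (A) and (B) hold, and $S_t\subset\{\beta^j_t,\beta^j_{t-}:j\le J\}$ is finite. The indices may cross and the weights may vanish. If all $a^j\ge0$, then (A+) holds.

Three comments complete the setting.

1. The representation (2.1) is not in itself a restriction. If $\int(|x|^\beta\wedge1)F_t(dx)$ is bounded, Mellin inversion of (2.3) gives (2.1) with $S=\{\Re z=\beta\}$. Then $\gamma(S)=2-\beta$, which is the exponent of [8].

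2. For $S=[\rho,\beta]$, the function $\Re\sqrt{(z-\rho)^2-(\beta-\rho)^2}$ is harmonic in the slit half-plane and vanishes on its boundary. It differs from $\Re z$ by a bounded function. Hence $\gamma(S)=\sqrt{(2-\beta)(2+\beta-2\rho)}$. For $\rho=\beta/2$ this exceeds 1 exactly when $\beta<3/2$.

3. The upper bounds below that concern a single process extend, by the usual localization, to processes that satisfy the assumptions locally.

## 3. First estimators of $C_T$

From now on we write $\Delta=\Delta_n$, take $n$ large, and set
$$L=\lceil\log(1/\Delta)\rceil,\qquad U=L^{-3}\Delta^{-1/2},\qquad \ell=\log U .$$
For $1\le j,k\le L$, define weights and spans by
$$\lambda_j=2(-1)^{j+1}\binom{2L}{L-j}\Big/\binom{2L}{L},\qquad m_k=Lk^2,\qquad a_k=\frac{\lambda_k}{1-m_k},$$
and put $m_0=1$ and $a_0=1-\sum_{k\ge1}a_k$. The test functions are
$$f(x)=2\sum_{j=1}^L\lambda_j\frac{1-\cos jx}{j^2},\qquad f_u(x)=u^{-2}f(ux).$$

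For $1\le l\le L$, let $I_l$ be the set of integers $i$ with $(l-1)T/L\le i\Delta<lT/L$ and $(i+L^3)\Delta\le T$. The first estimator on block $l$ is
$$\widehat C_l(u)=\sum_{k=0}^L\frac{a_k}{m_k}\sum_{i\in I_l}f_u\big(X_{(i+m_k)\Delta}-X_{i\Delta}\big).\tag{3.1}$$
We use it on a logarithmic scale:
$$y_l(x)=\widehat C_l(e^x)\quad\text{for }0\le x\le\ell,\qquad y_l(x)=0\quad\text{for }x<0 .$$

Let $V_l$ be the expression (3.1) with $x^2$ in place of $f_u(x)$ and $X^c$ in place of $X$. Put
$$\kappa(z)=2\sum_{j=1}^L\lambda_jj^{z-2},\qquad \nu_l(dz)=\kappa(z)\,\Delta\sum_{i\in I_l}\mu_{i\Delta}(dz),$$
and define $e_l$ by
$$y_l(x)=V_l+\int e^{(z-2)x}\nu_l(dz)+e_l(x),\qquad x\le\ell .\tag{3.2}$$

**Theorem 1.** *Assume (A) and (B). There is a constant $K$, depending only on $A,T,\beta,\rho$, with the following properties.*

*(a) The total variation of $\nu_l$ is at most $K$. Under (A+), $\nu_l$ is positive.*

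*(b) $\mathbb E\big|\sum_lV_l-R^n\big|\le K\sqrt\Delta\,(\log L)/\sqrt L$.*

*(c) $\mathbb E|e_l(x)|\le KL\,e^{(\rho-2)x}$ for all $l$ and all $x\le\ell$.*

The Gaussian sampling error is contained in $V_l$, which does not depend on $x$. It remains to extract this constant from (3.2), and that is a deterministic problem.

## 4. Efficient estimators of $C_T$

A *filter* on $[0,a]$ is a finite real signed measure $p$ on $[0,a]$ with total mass 1. We write
$$(p\star y)(x)=\int y(x+s)\,p(ds),\qquad \hat p(z)=\int e^{(z-2)s}p(ds),$$
$$\|p\|=\int e^{(\rho-2)s}|p|(ds),\qquad \|y\|_{r,I}=\int_I|y(x)|\,e^{(2-r)x}dx .$$

**The general estimator.** We look for a filter of small norm that makes $y_l$ nearly constant. For filters $p$ on $[0,\ell]$ and real numbers $c$, consider the convex criterion
$$\mathcal C_l(p,c)=\|p\|+\|p\star y_l-c\|_{\rho,[-\ell-1,0]}.\tag{4.1}$$
Its infimum is at least $U^{\rho-2}>0$. Choose $(p_l,\hat c_l)$ at which it is at most twice the infimum, and set $\widehat C^n=\sum_l\hat c_l$.

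This estimator uses $\rho$, but neither $\beta$, nor $A$, nor the spectrum. For comparison, the correction in [9] amounts to choosing a filter with two atoms so that $p\star y$ takes the same value at two points.

**The estimator for mixtures.** Let $r_l$ be the smallest $r\in\{0,1/L,2/L,\dots\}$ for which some real $c$ and some finite positive measure $\nu$ on $[0,2-1/L]$ satisfy
$$\Big\|y_l-c-\int e^{(\alpha-2)x}\nu(d\alpha)\Big\|_{r,[0,\ell]}<L^4.\tag{4.2}$$
Such an $r$ exists because $\|y_l\|_{r,[0,\ell]}\to0$ as $r\to\infty$. Take a solution $(\hat c_l^+,\nu_l^+)$ for $r=r_l$, and set $\widehat C^{n,+}=\sum_l\hat c_l^+$. This estimator uses no parameter of the model.

In both definitions one may restrict the choice to rational $c$ and to measures with finitely many rational atoms and weights. This changes neither the infimum in (4.1) nor the solvability of (4.2). Taking the first admissible pair in a fixed enumeration makes the estimators measurable.

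**Theorem 2.** *Assume (A) and (B). Let $d_0>0$, and let $\Omega_0$ be an event on which $d(S_t)<d_0$ for all $t\le T$. The following hold in restriction to $\Omega_0$.*

*(a) $\widehat C^n-R^n=o_P\big(\Delta^{\frac12\min(1,\,2-\rho-2d_0)}\big)$.*

*(b) Under (A+), $\widehat C^{n,+}-R^n=o_P\big(\Delta^{\frac12\min(1,\,2-\rho-d_0)}\big)$.*

*For a fixed spectrum $S$ with $d(S)<d_0$, these bounds are uniform over $\mathcal S(S,A)$ and $\mathcal S^+(S,A)$, respectively.*

Put $\widehat Q^n=\frac2{3\Delta}\sum_i(|\Delta_i^nX|\wedge L\sqrt\Delta)^4$.

**Corollary 3.** *Assume (A) and (B) with $\rho<1$. Suppose that almost surely $d(S_t)<(1-\rho)/2$ for all $t$, which holds if every $S_t$ is polar. Then $\widehat C^n$ is efficient. In restriction to $\{C_T>0\}$,*
$$\frac{\widehat C^n-C_T}{(\Delta\widehat Q^n)^{1/2}}\longrightarrow N(0,1)\quad\text{stably in law.}$$
*Under (A+), the same holds for $\widehat C^{n,+}$ as soon as $d(S_t)<1-\rho$ for all $t$.*

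In particular, $\widehat C^n$ is efficient for the three models listed in Example 1 and for Example 2.

## 5. Optimality

An estimator is a measurable function of the observations. Recall that $\gamma(S)=2-\rho-d(S)$.

**Theorem 4.** *Let $S$ be a spectrum and let $A>0$.*

*(a) For each $\gamma<\gamma(S)$ there are estimators with $\widetilde C^n-R^n=o_P(\Delta^{\min(1,\gamma)/2})$, uniformly over $\mathcal S(S,A)$.*

*(b) Let $\beta\in S$ and $\gamma>\gamma(S)$. For any estimators $\widetilde C^n$,*
$$\liminf_n\ \sup_{\mathcal S(S,A)}\mathbb P\big(|\widetilde C^n-C_T|>\Delta^{\gamma/2}\big)\ge\tfrac12 .$$
*Moreover, some Lévy process in $\mathcal S(S,A)$, not depending on $n$, satisfies*
$$\limsup_n\mathbb P\big(|\widetilde C^n-C_T|>\Delta^{\gamma/2}\big)\ge\tfrac12 .$$
*If $S$ is real, both statements hold with $\mathcal S^+(S,A)$.*

Adding the point $\beta$ to $S$ does not change $\gamma(S)$. The Brownian submodel rules out uniform errors of smaller order than $\sqrt\Delta$. So the minimax exponent is $\frac12\min(1,\gamma(S))$. By Theorem 2(b), $\widehat C^{n,+}$ attains it on all the classes $\mathcal S^+(S,A)$ at once.

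**Theorem 5.** *Let $S$ be closed and symmetric about the real axis, with $\beta\in S\subset\{1<\Re z\le\beta\}$. The following are equivalent.*

*(i) $S$ has logarithmic capacity zero.*

*(ii) For every $\rho\in[\beta/2,1)$, some estimator is efficient at each process in $\bigcup_A\mathcal S(S,A)$.*

*(iii) For every $\rho\in[\beta/2,1)$, some estimator has error $O_P(\sqrt\Delta)$ at each Lévy process in $\mathcal S(S,1)$.*

The last result shows that the factor 2 in Theorem 2(a) is not an artifact of our method.

**Theorem 6.** *Let $1\le\rho<\beta$ and $0\le\theta<2$. There are spectra $S^1,S^2$ of positive defect such that, for any $A>0$ and any estimators,*
$$\liminf_n\ \max_{i=1,2}\ \sup_{\mathcal S(S^i,A)}\mathbb P\big(|\widetilde C^n-C_T|>\Delta^{(2-\rho-\theta d(S^i))/2}\big)\ge\tfrac12 .$$

**Remark 7.** Outside the efficient regime we determine exponents only, and the boundary case $\gamma(S)=1$ is left open. The powers of $L$ in the estimators were chosen to simplify the proofs. We make no claim about finite samples.

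## 6. Proofs

### 6.1. Preliminaries

The constant $K$ may change from line to line. In Sections 6.1 and 6.2 it depends only on $A,T,\beta,\rho$.

The binomial theorem gives
$$\tfrac12f''(x)=\sum_{j=1}^L\lambda_j\cos jx=1-\binom{2L}{L}^{-1}\big(2\sin(x/2)\big)^{2L}.\tag{6.1}$$
Hence $\sum_j\lambda_j=1$, and $\sum_j\lambda_jj^{2r}=0$ for $1\le r<L$. For $1\le r\le L$ it follows that
$$\sum_{k=0}^La_km_k^r=1-\sum_{k=1}^L\lambda_k(1+m_k+\dots+m_k^{r-1})=0 .\tag{6.2}$$
Since $|\lambda_j|\le2$, we have $|a_k|\le4/m_k$ for $k\ge1$. Therefore
$$\sum_{k\ge0}a_k=1,\qquad\sum_{k\ge0}|a_k|\le K,\qquad\sum_{k\ge1}|a_k|\sqrt{m_k}\le K\frac{\log L}{\sqrt L}.\tag{6.3}$$

Clearly $|f'|\le4L$ and $|f''|\le4L$. From (6.1), $\binom{2L}L\ge4^L/(3L)$ and $4^{-L}\le\Delta$, we get
$$|f''(x)-2|\le6L\big(\Delta+1_{\{|x|>1\}}\big),\qquad |f'(x)-2x|\le6L|x|\big(\Delta+1_{\{|x|>1\}}\big).\tag{6.4}$$
By (6.1), $f'$ is concave on $[0,\pi]$, and it vanishes at both ends. Since $f$ is even and $2\pi$-periodic with $f(0)=0$, it is nonnegative.

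Finally, let $J=X-X^c$. Itô's formula and (A) give $\mathbb E(1-\cos v(J_{t+s}-J_t))\le Asu^\beta$ whenever $u\ge1$ and $0\le v\le u$. Averaging over $v\in[0,u]$ yields
$$\mathbb E\big((u|J_{t+s}-J_t|)\wedge1\big)^2\le Ksu^\beta,\qquad u\ge1.\tag{6.5}$$

### 6.2. Proof of Theorem 1

**(a)** We have $|\kappa|\le4L$ on $\Pi$ and $\Delta|I_l|\le K/L$. For real $\alpha\in[\rho,\beta]$, (2.3) gives $\kappa(\alpha)=\chi(\alpha)\int f(x)|x|^{-1-\alpha}dx\ge0$.

**(b)** We use the following fact here and in part (c). If $M_i$ is $\mathcal F_{(i+m)\Delta}$-measurable and $\mathbb E(M_i\mid\mathcal F_{i\Delta})=0$, then
$$\mathbb E\Big(\sum_iM_i\Big)^2\le2m\sum_i\mathbb EM_i^2 .\tag{6.6}$$

Let $V^{(k)}=m_k^{-1}\sum_i(X^c_{(i+m_k)\Delta}-X^c_{i\Delta})^2$, summed over $\bigcup_lI_l$. Each square is the integral of $c$ over its interval, plus a martingale increment of variance at most $K(m_k\Delta)^2$. The integrals contribute $C_T+O(L^3\Delta)$. So (6.6) gives
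$$\mathbb E|V^{(k)}-C_T|\le K\big(\sqrt{m_k\Delta}+L^3\Delta\big).$$
Also $\mathbb E|V^{(0)}-R^n|\le KL^3\Delta$, and $\sum_lV_l-V^{(0)}=\sum_{k\ge1}a_k(V^{(k)}-V^{(0)})$. Now apply (6.3).

**(c)** For $x<0$ the bound follows from (a) and $\mathbb E|V_l|\le K$. So let $u=e^x\in[1,U]$.

*Step 1: decomposition.* Fix $i$ and $k$, and put $t=i\Delta$ and $h=m_k\Delta$. Then
$$\Delta\le h\le L^{-3}u^{-2}.\tag{6.7}$$
Let $Y_s=X_{t+s}-X_t$, $Y^c_s=X^c_{t+s}-X^c_t$ and $\psi_t(v)=c_tv^2/2+\phi_t(v)$. For $0\le s\le h$, define
$$g(s,y)=\frac2{u^2}\sum_j\frac{\lambda_j}{j^2}\,\Re\big(1-e^{ijuy-(h-s)\psi_t(ju)}\big).$$
The exponentials have modulus at most 1. On an extension of the space, let $Y'$ be, conditionally on $\mathcal F$, a Lévy process with characteristics $(b_t,c_t,F_t)$. Then $g(s,y)=\mathbb E(f_u(y+Y'_{h-s})\mid\mathcal F)$.

Itô's formula for $g(s,Y_s)$ and for $(Y^c_s)^2$ gives
$$f_u(Y_h)-(Y^c_h)^2=\big(g(0,0)-hc_t\big)+D_1+D_2+M_1+M_2,$$
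where
$$D_1=\int_0^h(c_{t+s}-c_t)\big(\tfrac12\partial_y^2g(s,Y_s)-1\big)\,ds,$$
$$D_2=\frac2{u^2}\sum_j\frac{\lambda_j}{j^2}\,\Re\int_0^h\big(\phi_{t+s}(ju)-\phi_t(ju)\big)e^{ijuY_s-(h-s)\psi_t(ju)}\,ds,$$
$$M_1=\int_0^h\big(\partial_yg(s,Y_{s-})-2Y^c_s\big)\,dY^c_s,$$
and $M_2$ is the compensated sum of the jumps of $g(s,Y_s)$.

*Step 2: the terms $D_2$ and $M_2$.* By (6.7), $ju\le h^{-1/2}$ for $j\le L$. So (B) gives
$$\mathbb E|D_2|\le KLhu^{\rho-2}.$$
Next, $\int|e^{ivx}-1|^2F_{t+s}(dx)=2\Re\phi_{t+s}(v)$. The Cauchy–Schwarz inequality with weights $j^{-2}$ therefore gives
$$\mathbb EM_2^2\le Khu^{-4}\sum_jj^{-2}(ju)^\beta\le KLhu^{\beta-4}.$$

*Step 3: the terms $D_1$ and $M_1$.* Write $Y_s+Y'_{h-s}=H+H'$, where $H$ is the sum of the two continuous martingale parts. Then $\mathbb Ee^{wH}\le e^{w^2Ah/2}$ for real $w$, so
$$\mathbb EH^4\le Kh^2,\qquad\mathbb P(u|H|>1/2)\le2e^{-L^3/(8A)}\le K\Delta^2 .$$
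The bound (6.5) also holds for $Y'$, and hence $\mathbb E((u|H'|)\wedge1)^2\le Khu^\beta$. In particular, $\mathbb P(u|H+H'|>1)\le Khu^\beta$.

We have $\partial_y^2g(s,Y_s)=\mathbb E(f''(u(H+H'))\mid\mathcal F)$. Use (6.4), (B) and Hölder's inequality with $1/q+\rho/\beta=1$, where $q=\infty$ if $\rho=\beta$. This gives
$$\mathbb E|D_1|\le KLh\big(\Delta+h^{1/q}(hu^\beta)^{\rho/\beta}\big)=KLh(\Delta+hu^\rho)\le KLhu^{\rho-2}.$$

Similarly, $\partial_yg(s,Y_s)-2Y^c_s=\mathbb E(f_u'(H+H')-2H\mid\mathcal F)$, and
$$|f'_u(H+H')-2H|\le\frac{8L}u\big((u|H'|)\wedge1\big)+6L|H|\big(\Delta+1_{\{u|H|>1\}}\big).$$
The second moment of the right side is at most $KL^2(hu^{\beta-2}+h\Delta)$, which is at most $Ku^{\beta-4}$ by (6.7). So $\mathbb EM_1^2\le Khu^{\beta-4}$.

*Step 4: the main term.* We have $m_k\Delta|\psi_t(ju)|\le2A/L$. Taylor's formula, (6.2) and (6.3) give
$$\sum_k\frac{a_k}{m_k}\big(1-e^{-m_k\Delta\psi_t(ju)}\big)=\Delta\psi_t(ju)\Big(1+O\big((2A/L)^{L+1}\big)\Big).$$
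Also $L(2A/L)^{L+1}\le K\Delta$. Recall that $g$ and $h$ depend on $k$. Using $\sum_j\lambda_j=1$ and (2.1), we obtain
$$\sum_k\frac{a_k}{m_k}\big(g(0,0)-hc_t\big)=\Delta\int\kappa(z)u^{z-2}\mu_t(dz)+O(L\Delta u^{\rho-2}).$$

*Step 5: summation.* Sum over $i\in I_l$ and over $k$ with weights $a_k/m_k$. Step 4 produces the integral in (3.2), with error at most $KLu^{\rho-2}$. The terms $D_1$ and $D_2$ contribute at most $KLu^{\rho-2}$ in $\mathbb L^1$. By (6.6), the martingale terms contribute at most $K\sqrt L\,u^{\beta/2-2}$ in $\mathbb L^2$. Since $\beta/2\le\rho$, this proves (c). ∎

### 6.3. Ideal filters

Fubini's theorem shows that, for a filter $p$ on $[0,a]$ and any filter $p'$,
$$\|p\star y\|_{\rho,I}\le\|p\|\,\|y\|_{\rho,I+[0,a]},\qquad\|p*p'\|\le\|p\|\,\|p'\|,\qquad\widehat{p*p'}=\hat p\,\hat p'.\tag{6.8}$$
Filtering preserves constants and multiplies $e^{(z-2)x}$ by $\hat p(z)$.

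**Lemma 8.** *Let $S$ be a spectrum and $\gamma<\gamma(S)$. There is a compact set $E\subset\Pi\setminus S$ such that, for every large $a$, some filter $p$ on $[0,a]$ satisfies*
$$\|p\|\le e^{-\gamma a},\qquad\sup_{\Pi\setminus E}|\hat p|\le e^{-\gamma a}.$$

*Proof.* We use two classical facts. Let $\mathcal K$ be a compact set containing the closed unit disc $\overline{\mathbb D}$. Let $g_{\mathcal K}$ be the Green function, with pole at infinity, of the unbounded component of its complement, and let $w$ lie in that component.

First, $g_{\mathcal K}(w)=\log|w|-\mathbb E\log|w'|$, where $w'$ is the point at which Brownian motion from $w$ first hits $\mathcal K$. Second, the Fekete polynomials $Q_k$ of $\mathcal K$, of degree $k$, satisfy
$$\frac1k\log\frac{|Q_k(w)|}{\max_{\mathcal K}|Q_k|}\longrightarrow g_{\mathcal K}(w);$$
see [16, Theorems 5.5.2 and 5.5.7].

Choose $\gamma'\in(0,\gamma(S))$ and $\varepsilon\in(0,1)$ with $(1-\varepsilon)\gamma'>\gamma$. Put $M=2e^{2/\varepsilon}$ and $S'=S\cap\{|\Im z|\le M\}$, so that $\gamma(S')>\gamma'$. For $\eta>0$, take
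$$\mathcal K=\overline{\mathbb D}\cup\{e^{\eta(z-\rho)}:z\in S'\},\qquad w=e^{\eta(2-\rho)}.$$
Then $|w|$ exceeds the modulus of every point of $\mathcal K$. By conformal invariance,
$$g_{\mathcal K}(w)=\eta\big(2-\mathbb E(\Re B_{\tau_\eta})\big),$$
where $\tau_\eta$ is the hitting time of $\{\Re z=\rho\}\cup(S'+2\pi i\eta^{-1}\mathbb Z)$.

The path of $B$ is bounded until it meets the line. So for small $\eta$ it avoids the nontrivial translates of $S'$, and bounded convergence gives $g_{\mathcal K}(w)/\eta\to\gamma(S')$. Fix $\eta$ with $g_{\mathcal K}(w)>\eta\gamma'$.

There is then a polynomial $Q$, of some degree $k$, with $|Q|<1$ on $\mathcal K$ and $|Q(w)|\ge e^{k\eta\gamma'}$. Since $\mathcal K$ is symmetric, we may replace $Q(\zeta)$ by $Q(\zeta)\overline{Q(\bar\zeta)}$ and assume that $Q$ has real coefficients. Set
$$E=\{z\in\Pi:|\Im z|\le M,\ |Q(e^{\eta(z-\rho)})|\ge1\}.$$
This set is compact and disjoint from $S$.

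Let $m=\lfloor(1-\varepsilon)a/(k\eta)\rfloor$. Define a filter $p_1$ on $[0,(1-\varepsilon)a]$ by
$$\hat p_1(z)=\big(Q(e^{\eta(z-\rho)})/Q(w)\big)^m.$$
By Cauchy's inequality, the coefficients of $Q^m$ have modulus at most 1. So, for large $a$,
$$\|p_1\|\le(mk+1)e^{-mk\eta\gamma'}\le e^{-\gamma a}.$$
The bound $e^{-\gamma a}$ also holds for $|\hat p_1(z)|$ when $z\in\Pi\setminus E$ and $|\Im z|\le M$. On all of $\Pi$ we have $|\hat p_1|\le e^a\|p_1\|$, because $\beta-\rho\le1$.

Let $p_2$ be the $\lfloor\varepsilon a\rfloor$-fold convolution of the uniform law on $[0,1]$. Then $\|p_2\|\le1$, and $|\hat p_2|\le1$ on $\Pi$. For $z\in\Pi$ with $|\Im z|>M$ and large $a$,
$$|\hat p_2(z)|\le(2/M)^{\lfloor\varepsilon a\rfloor}\le e^{-a}.$$
The filter $p=p_1*p_2$ has the required properties. ∎

### 6.4. Proofs of Theorem 2, Corollary 3 and Theorem 4(a)

Let $\Omega_n$ be the event that $\|e_l\|_{\rho,[-\ell-1,\ell]}<L^4$ for all $l$. Theorem 1(c) and Markov's inequality give $\mathbb P(\Omega_n^c)\le K/L$.

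In Steps 1–3 we work on $\Omega_n$ and fix a block $l$. We suppose that $\nu_l$ is carried by $\Pi\setminus E$, where $E$ and $\gamma$ are as in Lemma 8, and that $n$ is large.

*Step 1: known spectrum.* Take the filter $p$ of Lemma 8 with $a=\ell-1$. By (3.2) and (6.8),
$$\Big|\int_0^1(p\star y_l)(x)\,dx-V_l\Big|\le KL^4U^{-\gamma}.$$
Sum these integrals over $l$ and use Theorem 1(b). Since $\gamma<\gamma(S)$ is arbitrary, this proves Theorem 4(a).

*Step 2: the general estimator.* Take the filter $p$ of Lemma 8 with $a=\ell$. For $x\le0$ and $z\in\Pi$ we have $|e^{(z-\rho)x}|\le1$. So (3.2) and (6.8) give $\mathcal C_l(p,V_l)\le KL^4U^{-\gamma}$. By construction, $\mathcal C_l(p_l,\hat c_l)$ is at most twice this.

Filters commute and preserve constants. On $[-\ell-1,-\ell]$ we therefore have
$$\hat c_l-V_l=p_l\star(p\star y_l-V_l)-p\star(p_l\star y_l-\hat c_l).$$
Take the norm $\|\cdot\|_{\rho,[-\ell-1,-\ell]}$ of both sides and use (6.8):
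$$e^{-(2-\rho)(\ell+1)}|\hat c_l-V_l|\le\mathcal C_l(p_l,\hat c_l)\,\mathcal C_l(p,V_l).$$
Thus
$$|\hat c_l-V_l|\le KL^8U^{2-\rho-2\gamma}.\tag{6.9}$$

*Step 3: the estimator for mixtures.* Assume (A+). The pair $(V_l,\nu_l)$ solves (4.2) for every $r\ge\rho$, so $r_l\le\rho+1/L$. Since $e^{\ell/L}\le2$, the function
$$\delta(x)=V_l-\hat c_l^++\int e^{(\alpha-2)x}(\nu_l-\nu_l^+)(d\alpha)$$
satisfies $\|\delta\|_{\rho,[0,\ell]}\le3L^4$.

Take the filter $p$ of Lemma 8 with $a=\ell/2-1$. Let $p_0$ be the filter on $\{0,1\}$ with
$$\hat p_0(z)=\frac{e^{z-2}-e^{-1/L}}{1-e^{-1/L}};$$
its total variation is at most $4L$. Put $w=p*p$ and $w'=w*p_0$. Both are filters on $[0,\ell-1]$. Their norms, and the moduli of their transforms on $\Pi\setminus E$, are at most $KLU^{-\gamma}$.

On $[0,2-1/L]$ we have $\hat w\ge0\ge\hat w'$. Since $\nu_l^+$ is positive, for $x\in[0,1]$,
$$(w\star\delta)(x)-KLU^{-\gamma}\le V_l-\hat c_l^+\le(w'\star\delta)(x)+KLU^{-\gamma}.$$
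Integrating over $[0,1]$ and using (6.8) gives
$$|\hat c_l^+-V_l|\le KL^5U^{-\gamma}.\tag{6.10}$$

*Step 4: moving spectra.* Fix $\omega\in\Omega_0$. For each $t$, choose $d_t\in(d(S_t),d_0)$. Let $E_t$ be given by Lemma 8 for $S_t$ and $\gamma=2-\rho-d_t$.

The set $\{s:S_s\cap E_t=\emptyset\}$ contains $t$. It is open in $[0,T]$, because $E_t$ is compact and $s\mapsto S_s$ has a closed graph. Finitely many such sets cover $[0,T]$. Let $d'<d_0$ be the largest of the corresponding numbers $d_t$.

For $n\ge n_0(\omega)$, each block lies in one member of this cover. If also $\omega\in\Omega_n$, then (6.9) holds for every $l$ with $\gamma=2-\rho-d'$, and so does (6.10) under (A+). Hence
$$\Big|\widehat C^n-\sum_lV_l\Big|\le KL^9U^{-(2-\rho-2d')},\qquad\Big|\widehat C^{n,+}-\sum_lV_l\Big|\le KL^6U^{-(2-\rho-d')}.$$
Since $d'<d_0$ and $\mathbb P(\Omega_n)\to1$, Theorem 2 follows from Theorem 1(b). For a fixed spectrum, one deterministic set $E$ serves all blocks and all processes. This gives the uniformity.

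*Step 5: Corollary 3.* Efficiency follows from (1.1) and Theorem 2, with $d_0=(1-\rho)/2$ or $d_0=1-\rho$. It remains to show that $\widehat Q^n\to2\int_0^Tc_s^2\,ds$ in probability.

By (6.5) with $u=\Delta^{-1/2}$, replacing $X$ by $X^c$ changes $\widehat Q^n$ by at most $KL^4\Delta^{1/2-\beta/4}$ in $\mathbb L^1$. Since $\mathbb P(|\Delta^n_iX^c|>L\sqrt\Delta)\le2e^{-L^2/(2A)}$, the truncation can then be dropped. What is left is twice the realized quarticity of $X^c$, which has the stated limit because $c$ is bounded. ∎

### 6.5. Two Lévy processes that cannot be told apart

In this subsection and the next, $K$ may also depend on the set $S'$.

**Lemma 9.** *Let $S'$ be a compact spectrum contained in $\{\Re z>\rho\}$. For large $n$ there are points $z_1,\dots,z_N\in S'$, complex numbers $r_1,\dots,r_N$ (real if $S'$ is real), a real number $r_0$, and a real, even, continuous function $D$, such that*
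$$N\le KL,\qquad\max_{j\ge1}|r_j|\le K,\qquad|D(v)|\le K|v|^\rho,\qquad K^{-1}L^{-3}\Delta^{\gamma(S')/2}\le r_0\le KL,$$
*and the following holds. Put $\psi^0(v)=L^{-1}(v^2/2+|v|^\beta+|v|^\rho)$. For any partition $J\cup J'$ of $\{1,\dots,N\}$, the functions*
$$\psi=\psi^0+L^{-3}\Big(D-\sum_{j\in J}\Re(r_j|v|^{z_j})\Big),\qquad\psi'=\psi^0+L^{-3}\Big(r_0v^2+\sum_{j\in J'}\Re(r_j|v|^{z_j})\Big)$$
*are exponents of symmetric Lévy processes. The total variation distance between the laws of their observations tends to 0.*

*Proof. Step 1: the points.* Put $\Lambda=L^2\Delta^{-1/2}$. Let
$$G(z,z')=\log\Big|\frac{z+\bar z'-2\rho}{z-z'}\Big|$$
be the Green function of $\{\Re z>\rho\}$. Among all finite families in $S'$, of any size and including the empty one, maximize
$$\log\Lambda\sum_j(\Re z_j-\rho)-\sum_{j<k}G(z_j,z_k).$$
On $S'\times S'$, the function $G$ is lower semicontinuous, infinite on the diagonal, and bounded below by a positive constant. So the maximum is attained, at $N\le KL$ distinct points.

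Removing a point or adding one cannot increase the value. Therefore
$$\sum_{k\ne j}G(z_j,z_k)\le(\Re z_j-\rho)\log\Lambda,\qquad\sum_kG(z,z_k)\ge(\Re z-\rho)\log\Lambda\quad(z\in S').\tag{6.11}$$
The second inequality also holds on the line $\Re z=\rho$. With $\tau$ defined from $S'$, the process $\sum_kG(B_{t\wedge\tau},z_k)$ is a nonnegative local martingale. Fatou's lemma gives
$$\sum_kG(2,z_k)\ge d(S')\log\Lambda.\tag{6.12}$$

*Step 2: the coefficients.* Let
$$\Psi(z)=\frac{\varsigma}{(z-2)(z+1)^3}\prod_k\frac{z+\bar z_k-2\rho}{z-z_k},$$
where $|\varsigma|=1$ is chosen to make the residue at 2 positive. Define
$$D(v)=\Re\Big(\frac{-1}{2\pi i}\int_{\rho-i\infty}^{\rho+i\infty}|v|^z\Lambda^{\rho-z}\Psi(z)\,dz\Big).$$
On the line of integration the product has modulus 1, so $|\Psi(z)|\le K(1+|z|)^{-4}$. Hence $|D(v)|\le K|v|^\rho$. The function $\chi\Psi$ is also integrable on this line, uniformly in $n$. By (2.3) and Fubini's theorem,
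$$D(v)=\int(1-\cos vx)\,h(x)\,|x|^{-1-\rho}dx\qquad\text{with }|h|\le K.\tag{6.13}$$

For $|v|\le\Lambda$ we can close the contour on the right. This gives
$$D(v)=r_0v^2+\sum_{j\ge1}\Re(r_j|v|^{z_j}),\qquad|v|\le\Lambda,\tag{6.14}$$
where $r_0$ and $r_j$ are the residues of $\Lambda^{\rho-z}\Psi(z)$ at 2 and at $z_j$.

The first inequality in (6.11) gives $|r_j|\le K$ for $j\ge1$. Inequality (6.12) gives $r_0\ge\Lambda^{-\gamma(S')}/27$, which implies the stated lower bound because $\gamma(S')\le3/2$. Taking $v=1$ in (6.14) gives $r_0\le KL$.

*Step 3: positivity.* The Lévy density of $\psi^0$ is at least $(KL)^{-1}(|x|^{-1-\beta}+|x|^{-1-\rho})$. By (2.3) and (6.13), the other terms change it by at most $KL^{-2}(|x|^{-1-\beta}+|x|^{-1-\rho})$. So $\psi$ and $\psi'$ are Lévy exponents for large $n$.

*Step 4: total variation.* By (6.14), $\psi=\psi'$ on $[-\Lambda,\Lambda]$. The two laws of an increment can thus be written as $\varphi*P$ and $\varphi*P'$. Here $\varphi$ is the $N(0,\Delta/L)$ density, and $P,P'$ are probability measures whose Fourier transforms agree on $[-\Lambda,\Lambda]$.

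Fix a smooth function $\xi$ that equals 1 on $[-\frac12,\frac12]$ and vanishes outside $[-1,1]$. Obtain $\tilde\varphi$ from $\varphi$ by multiplying its Fourier transform by $\xi(v/\Lambda)$. Then $\tilde\varphi*(P-P')=0$, so
$$\|\varphi*(P-P')\|_{\mathbb L^1}\le2\|\varphi-\tilde\varphi\|_{\mathbb L^1}.$$
After a rescaling that preserves the $\mathbb L^1$ norm, $\varphi-\tilde\varphi$ has Fourier transform $e^{-v^2/2}(1-\xi(v/L^{3/2}))$. This function and its derivative have $\mathbb L^2$ norms at most $Ke^{-L^3/16}$. By Cauchy–Schwarz and Plancherel, $\|\varphi-\tilde\varphi\|_{\mathbb L^1}\le Ke^{-L^3/16}$.

There are at most $T/\Delta\le Te^L$ independent increments, and the claim follows. ∎

### 6.6. Proofs of Theorems 4(b), 5 and 6

**Proof of Theorem 4(b).** Let $S'=S\cap\{\Re z\ge\rho+\varepsilon,\ |\Im z|\le1/\varepsilon\}$. For almost every Brownian path, the times $\tau$ for $S$ and for $S'$ agree when $\varepsilon$ is small. So we can fix $\varepsilon$ with $\gamma(S')<\gamma$.

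Consider triples $\vartheta=(c,\mu,k)$, where $c\ge0$, $\mu$ is a Hermitian measure on $S$, and $k$ is a bounded continuous real function on $(0,\infty)$. Let $\Theta$ be the set of those for which
$$cv^2/2+\int|v|^z\mu(dz)+k(|v|)\,|v|^\rho$$
is a Lévy exponent. For the statement about $\mathcal S^+$, require also $\mu\ge0$. With the norm $c+|\mu|(S)+\sup|k|$, the set $\Theta$ is a complete convex cone.

Let $\Theta_A$ be its open subset where $c>0$ and the norm is less than $A$. Then $\Theta_A$ is a nonempty Baire space, and the corresponding Lévy processes belong to the class. Write
$$\pi_n(\vartheta)=\mathbb P_\vartheta\big(|\widetilde C^n-cT|>\Delta^{\gamma/2}\big).$$

Lemma 9 provides $\vartheta_n,\vartheta_n'\in\Theta$ with norms $O(1/L)$. In the positive case, take $J=\{j:r_j<0\}$. Their values of $cT$ differ by $2TL^{-3}r_0$, which exceeds $2\Delta^{\gamma/2}$ for large $n$. Adding an independent process does not increase total variation. So, for every $\vartheta\in\Theta_A$,
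$$\pi_n(\vartheta+\vartheta_n)+\pi_n(\vartheta+\vartheta_n')\ge1-o(1).\tag{6.15}$$
Both arguments converge to $\vartheta$, and the first claim follows.

On $\Theta_A$, Fourier inversion and Scheffé's lemma show that the law of the observations is continuous in total variation. Hence each $\pi_n$ is lower semicontinuous. The sets
$$\{\vartheta\in\Theta_A:\pi_n(\vartheta)>\tfrac12-\tfrac1m\text{ for some }n\ge m\},\qquad m\ge1,$$
are therefore open, and they are dense by (6.15). By Baire's theorem they have a common point. This proves the second claim. ∎

**Proof of Theorem 5.** Corollary 3 shows that (i) implies (ii), and (ii) clearly implies (iii).

Suppose that $S$ is not polar. Then $B$ hits $S$ before the line $\Re z=1$ with positive probability. So the defect $d_1$ computed with $\rho=1$ is positive. For $\rho<1$, the same paths show that $d(S)\ge d_1$.

Choose $\rho\in[\beta/2,1)$ with $1-\rho<d_1$. Then $\gamma(S)<1$, and Theorem 4(b) with $\gamma\in(\gamma(S),1)$ shows that (iii) fails. ∎

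**Proof of Theorem 6.** Fix distinct $\alpha_1,\alpha_2\in(\rho,\beta)$. For $m>0$, put
$$g_i=m(\alpha_i-\rho)G(2,\alpha_i),\qquad E_i=\{z:G(z,\alpha_i)\ge g_i\}.$$
For large $m$ these are disjoint closed discs in the interior of $\Pi$, and they shrink to $\alpha_1$ and $\alpha_2$.

From a point $z\notin E_i$ of the half-plane, Brownian motion hits $E_i$ before the line $\Re z=\rho$ with probability $G(z,\alpha_i)/g_i$. By the strong Markov property, $B$ hits both discs before the line with probability $O(m^{-2})$. Therefore
$$d(E_i)\sim1/m,\qquad d(E_1\cup E_2)\sim2/m\qquad(m\to\infty).$$

Fix $m$ with $d(E_1\cup E_2)>\theta\max_id(E_i)$. Set $S^i=E_i\cup\{\beta\}$, so that $d(S^i)=d(E_i)$. Apply Lemma 9 with $S'=E_1\cup E_2$ and $J=\{j:z_j\in E_1\}$.

For large $n$, the two processes lie in $\mathcal S(S^1,A)$ and $\mathcal S(S^2,A)$, respectively, and the total variation distance between their observations tends to 0. Their integrated volatilities differ by at least
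$$K^{-1}L^{-6}\Delta^{(2-\rho-d(E_1\cup E_2))/2}.$$
This eventually exceeds the sum of the two thresholds in the statement. So the two error probabilities add up to at least $1-o(1)$. ∎
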